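\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbf R}
\newcommand{\E}{\mathbf E}
\renewcommand{\P}{\mathbf P}
\newcommand{\1}{\mathbf 1}
\newcommand{\ud}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\qv}[1]{\|#1\|_{\rm qv}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\vol}{vol}

\title{\Large\bfseries Sudakov Minoration and Majorizing Measures for Strongly Rayleigh
Processes via Quadratic Variations, Exponential Weights, and Stable Polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

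\begin{document}
\maketitle

\begin{abstract}
We study the supremum of a family of linear statistics of a strongly Rayleigh measure,
such as a determinantal measure or a random spanning tree. We prove that Talagrand's
Sudakov minoration for Bernoulli processes holds for every such measure, with a universal
constant and with distances measured by the true standard deviation. We also prove a
majorizing measures theorem: up to an additive $\gamma_1$ term in the uniform norm, the
expected supremum has the same order as that of the Gaussian process with the same
covariance. A third result is a Gaussian approximation for maxima, with polylogarithmic
dependence on the number of statistics.

The lower bounds have two ingredients. An exact identity for exponential weights gives a
majorizing measures lower bound for arbitrary continuous martingales in terms of their
terminal quadratic variations. A concavity property of stable polynomials shows that these
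quadratic variations concentrate when a strongly Rayleigh vector is revealed coordinate by
coordinate. As an application, we determine the order of the cap discrepancy of the
harmonic ensemble on the sphere.
\end{abstract}

\tableofcontents

\section{Introduction}

The uniform error of a random sample, the discrepancy of a random point set, and the largest
fluctuation of a random tree across a family of cuts are all suprema of linear statistics.
Given a random vector $X\in\{0,1\}^n$ and a finite set $T\subset\R^n$, write
\[
X_t=\langle t,X-\E X\rangle,\qquad S(T)=\E\max_{t\in T}X_t,\qquad
d(t,t')=\sqrt{\Var(X_t-X_{t'})}.
\]
Let $(G_t)_{t\in T}$ be the centered Gaussian process with the covariance of $(X_t)_{t\in T}$,
and let $w(T)=\E\max_{t\in T}G_t$ be the corresponding Gaussian width. For a pseudometric
$\rho$ on $T$ and $\alpha\in\{1,2\}$, set
\[
\gamma_\alpha(T,\rho)=\inf\;\max_{t\in T}\sum_{k\ge0}2^{k/\alpha}\diam_\rho(A_k(t)).
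\]
The infimum runs over admissible sequences, that is, increasingly fine partitions
$\mathcal A_k$ of $T$ with $\mathcal A_0=\{T\}$ and $|\mathcal A_k|\le2^{2^k}$, and $A_k(t)$ is
the cell of $t$ in $\mathcal A_k$. By the majorizing measures theorem \cite{Tal21}, we have
$w(T)\asymp\gamma_2(T,d)$. Here $\lesssim$, $\gtrsim$ and $\asymp$ hide universal constants.

For independent fair coins, the relation between $S(T)$ and $w(T)$ is classical. Talagrand
\cite{Tal93} proved that if $\|t\|_\infty\le b$ on $T$ and the points of $T$ are
$a$-separated for $d$, then
\begin{equation}\label{eq:sudakov}
S(T)\gtrsim\min\Big\{a\sqrt{\log|T|},\ \frac{a^2}{b}\Big\}.
\end{equation}
He also showed that $S(T)\asymp w(T)$ as soon as $\gamma_1(T,\ell_\infty)$ is small compared
with $w(T)$; see \cite[Chapter 6]{Tal21}. The minoration \eqref{eq:sudakov} is the basic
lower bound for empirical and infinitely divisible processes, and it is an input to
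Bednorz and Lata{\l}a's solution of the Bernoulli conjecture \cite{BL14}.

This paper asks whether these results survive negative dependence. Following Borcea,
Br\"and\'en and Liggett \cite{BBL09}, we call $X$ (or its law) \emph{strongly Rayleigh} if the
polynomial $\E\prod_iz_i^{X_i}$ is \emph{stable}, meaning that it does not vanish when all
$z_i$ lie in the open upper half-plane. The class contains product measures, sampling
without replacement, weighted spanning trees, determinantal measures with Hermitian kernel,
and symmetric exclusion started from a product measure. The choice of distance matters here.
Repulsion can make $\Var X_t$ arbitrarily small compared with $\sum_it_i^2\Var X_i$, so a
comparison with independent variables does not identify the scale of the process.

The known nonasymptotic results for this class are mainly upper bounds. Pemantle and Peres
\cite{PP14} proved concentration for Lipschitz functions, and Adamczak and Polaczyk
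\cite{AP23} obtained weighted versions. For determinantal processes, Bernstein inequalities
with the true variance appear in \cite{BD14,BGST24}. Central limit theorems are available for
a fixed number of statistics \cite{Sos02,GLP17,MS19}, but they do not produce the factor
$\sqrt{\log|T|}$. Lower bounds for other dependent vectors have used structure that is absent
here, such as log-concavity and sign symmetry \cite{BMM26}, or a quadratic bound on the
relative entropy of translates \cite{PZ26}. Zadik \cite{Zad26} asks how far Bayesian
arguments for such lower bounds reach beyond the Gaussian measure, and Liu and Zadik
\cite{LZ26} treat independent signs. We have not seen the strongly Rayleigh case stated as a
formal conjecture. To our knowledge, however, \eqref{eq:sudakov} was not known for general
determinantal measures, or even for spanning trees.

We prove both results for all strongly Rayleigh measures
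(Theorems \ref{thm:sudakov} and \ref{thm:mmt}). The argument draws on two tools.
\begin{itemize}
\item \textbf{Second-order exponential weights.} In prediction with expert advice, one can
weight each expert by the exponential of its excess gain, penalized by the squared
increments of that gain \cite{CMS07,GSE14,KE15}. These weights were designed to bound the
regret from above. In continuous time their sum is exactly conserved, and we use the
resulting identity to bound the regret, and hence the maximum, from below.
\item \textbf{Quotients of stable polynomials.} A hyperbolic polynomial divided by a
directional derivative is concave on the hyperbolicity cone \cite{BGLS01}. Applied to both
$X$ and $\1-X$, this fact controls the change in the variance of a linear statistic when one
coordinate is revealed.
\end{itemize}

The same analysis gives three further results.
\begin{itemize}
\item \textbf{A lower bound for arbitrary continuous martingales.} If the terminal quadratic
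variations of the differences dominate $\rho^2$, the expected maximum is at least of order
$\gamma_2(T,\rho)$; see Theorem \ref{thm:mart}.
\item \textbf{A high-dimensional central limit theorem.} The maximum of many linear
statistics is close in law to its Gaussian counterpart, in the range obtained for
independent sums by Chernozhukov, Chetverikov and Kato \cite{CCK17}; see
Theorem \ref{thm:clt}.
\item \textbf{The discrepancy of the harmonic ensemble.} The upper bound of Beltr\'an, Marzo
and Ortega-Cerd\`a \cite{BMO16} is sharp, including its logarithmic factor; see
Section \ref{sec:example}.
\end{itemize}

\section{Suprema of strongly Rayleigh processes}

Throughout this section, $X$ is strongly Rayleigh and $T\subset\R^n$ has $m\ge2$ elements.
We fix $b$ and $\sigma$ such that $\|t\|_\infty\le b$ and $\Var X_t\le\sigma^2$ for all
$t\in T$. No constant depends on $n$ or on the law of $X$. The proofs are completed in
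Section \ref{sec:proofs}.

\begin{theorem}[Sudakov minoration]\label{thm:sudakov}
Suppose that $d(t,t')\ge a>0$ for all distinct $t,t'\in T$. Then \eqref{eq:sudakov} holds.
Moreover, there is a universal $c>0$ such that, whenever $\log m\le ca^2/b^2$,
\begin{equation}\label{eq:sudakovtail}
\P\Big\{\max_{t\in T}X_t\le c\,a\sqrt{\log m}\Big\}\le2m^{-ca^2/\sigma^2}.
\end{equation}
\end{theorem}

The next result takes all scales of $T$ into account.

\begin{theorem}[Majorizing measures]\label{thm:mmt}
It holds that
\[
S(T)+\gamma_1(T,\ell_\infty)\asymp\gamma_2(T,d)+\gamma_1(T,\ell_\infty).
\]
In particular, $S(T)\asymp w(T)$ whenever $\gamma_1(T,\ell_\infty)\le c\,w(T)$, for a
universal $c>0$.
\end{theorem}

When $w(T)$ is of order $\sigma\sqrt{\log m}$ and $b\sqrt{\log m}\ll\sigma$, the following
theorem also identifies the leading constant. We write $W_1$ for the Wasserstein distance
between the laws of two real random variables.

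\begin{theorem}[Gaussian approximation]\label{thm:clt}
For all real numbers $(y_t)_{t\in T}$,
\[
W_1\Big(\max_{t\in T}(X_t+y_t),\ \max_{t\in T}(G_t+y_t)\Big)
\lesssim(b\sigma^2\log^2m)^{1/3}+b\log m.
\]
In particular, the right-hand side bounds $|S(T)-w(T)|$ up to a universal factor.
\end{theorem}

\begin{remark}[Joint distribution functions]
Suppose that $\Var X_t\asymp\sigma^2$ on $T$. By Nazarov's inequality (see \cite{CCK17}), the
density of the Gaussian maximum is $O(\sqrt{\log m}/\sigma)$. Theorem \ref{thm:clt} then shows
that the joint distribution functions of $(X_t)$ and $(G_t)$ are uniformly close when
$\log^7m\ll\sigma^2/b^2$. This is the condition of \cite{CCK17}, with $\sigma^2/b^2$ in the
role of the sample size.
\end{remark}

\begin{remark}[Scope of the results]
The terms involving the uniform norm cannot be dropped. For fair coins and
$T=\{e_1,\dots,e_n\}$, we have $S(T)\le1$ and $w(T)\asymp\sqrt{\log n}$. We do not determine
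$S(T)$ in the regime where $\gamma_1(T,\ell_\infty)$ dominates. That would require an analogue
of the decomposition theorem of \cite{BL14}.
\end{remark}

\section{Majorizing measures for continuous martingales}

In this section, all martingales are continuous, start at zero, are bounded in $L^2$, and are
adapted to a common filtration. We write $\qv N=\langle N\rangle_\infty^{1/2}$. By the
Kunita--Watanabe inequality, this random quantity satisfies the triangle inequality almost
surely.

\begin{theorem}\label{thm:mart}
Let $(M^t)_{t\in T}$ be martingales indexed by a finite set with a deterministic pseudometric
$\rho$. Let $\mathcal E$ be the event that $\qv{M^t-M^{t'}}\ge\rho(t,t')$ for all $t,t'\in T$.
Then
\[
\E\max_{t\in T}M^t_\infty\gtrsim\P(\mathcal E)\,\gamma_2(T,\rho).
\]
\end{theorem}

Comparison theorems such as Hajek's \cite{Haj85} assume that the diffusion coefficients are
ordered at every instant. Here each pair may accumulate its variation at its own random
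times. This freedom is needed, because different linear statistics are resolved at different
stages of the revealing process. For upper bounds on martingale suprema by majorizing
measures, see \cite{BDR21}. At a single scale we also have a tail estimate.

\begin{proposition}\label{prop:tail}
Let $|T|=m\ge2$ and $0<a\le2\sigma$. Let $\mathcal E$ be the event that
$\qv{M^t-M^{t'}}\ge a$ and $\qv{M^t}\le\sigma$ for all distinct $t,t'\in T$. Then
\[
\P\Big(\mathcal E\cap\Big\{\max_{t\in T}M^t_\infty\le\tfrac1{64}a\sqrt{\log m}\Big\}\Big)
\le m^{-a^2/(2048\sigma^2)}.
\]
\end{proposition}

\subsection{An identity for exponential weights}

The following lemma is a continuous-time form of the potential argument in \cite{GSE14,KE15}.

\begin{lemma}\label{lem:weights}
Given martingales $N^1,\dots,N^m$ with $m\ge2$, and $\beta>0$, there is a martingale $\bar N$
such that the variables
\[
L_i=\beta(N^i_\infty-\bar N_\infty)-\tfrac{\beta^2}2\qv{N^i-\bar N}^2
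\]
satisfy $\sum_ie^{L_i}=m$ almost surely. Consequently, almost surely:
\begin{enumerate}
\item[(i)] $L_i\ge0$ for some $i$; and
\item[(ii)] for every $j$, either $L_j\ge\frac12\log m$, or $L_i\ge-\log m$ for some $i\ne j$.
\end{enumerate}
\end{lemma}

\begin{proof}
On the probability simplex, put $f_{ij}(p)=\beta p_i(\1_{i=j}-p_j)$. Extend $f_{ij}$ to $\R^m$
by composing with the metric projection onto the simplex. These functions are bounded and
Lipschitz, so the system
\[
\ud p_i=\sum_jf_{ij}(p)\,\ud N^j,\qquad p_i(0)=1/m,
\]
has a solution for all times \cite[Chapter IX]{RY99}. Since $\sum_if_{ij}=0$, we have
$\sum_ip_i=1$. Set $\bar N=\sum_j\int p_j\,\ud N^j$. Up to the first time that a coordinate of
$p$ vanishes, $\ud p_i=\beta p_i\,\ud(N^i-\bar N)$, and therefore
\[
p_i(s)=\frac1m\exp\Big(\beta(N^i_s-\bar N_s)-\frac{\beta^2}2\langle N^i-\bar N\rangle_s\Big).
\]
This expression is positive at every finite time, so $p$ never leaves the simplex. Hence
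$\bar N$ is bounded in $L^2$, and the identity follows as $s\to\infty$.

Claim (i) is immediate. For (ii), if $e^{L_j}<\sqrt m$, then the average of the other terms
exceeds $(m-\sqrt m)/(m-1)\ge1/2\ge1/m$.
\end{proof}

\begin{remark}[Statistical interpretation]
The measures $\ud\P_i=e^{L_i}\ud\P$ form an experiment with $m$ hypotheses whose uniform
mixture is exactly $\P$. In this experiment, $p(s)$ is the posterior law of the hypothesis.
The changes of drift play the part of the translations in the Gaussian shift model.
\end{remark}

\subsection{Proof of Theorem \ref{thm:mart}}

A \emph{separated tree} in $(T,\rho)$ is a finite rooted tree whose leaves are points of $T$,
in which each internal vertex $v$ has $m_v\ge2$ children and a scale $a_v>0$, subject to two
conditions. Leaves below distinct children of $v$ are at distance at least $a_v$, and
$a_{v'}\le a_v/4$ for every internal child $v'$ of $v$. Put $\ell_v=\sqrt{\log m_v}$. The
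\emph{size} of the tree is the minimum, over paths from the root to a leaf, of the sum of
$a_v\ell_v$ over the internal vertices of the path. We use the purely metric fact that some
separated tree has size $\gtrsim\gamma_2(T,\rho)$; see \cite[Section 3.1]{Tal21}.

Fix such a tree. Let $\lambda_v$ be the sum of $\ell_{v'}$ over $v$ and its ancestors, and set
$\beta_v=8\lambda_v/a_v$. Working from the leaves upwards, let $M^v$ be the martingale that
Lemma \ref{lem:weights} produces from the martingales of the children of $v$, with parameter
$\beta_v$. Denote the root by $o$. Repeated use of Lemma \ref{lem:weights}(i) gives
$\max_tM^t_\infty\ge M^o_\infty$ almost surely. Since $\E M^o_\infty=0$, it suffices to show that
on $\mathcal E$ the difference $\max_tM^t_\infty-M^o_\infty$ is at least $1/33$ times the size of
the tree.

Fix an outcome in $\mathcal E$. Call a child of $v$ \emph{close} if some leaf $t$ at or below it
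satisfies $\qv{M^t-M^v}<a_v/2$. By the triangle inequality, at most one child is close. Apply
Lemma \ref{lem:weights}(ii) with $j$ equal to this child, or to any child if none is close.
We obtain a child whose exponent $L$ is of one of two types:
\[
\text{type 1: }L\ge\tfrac12\ell_v^2;\qquad
\text{type 2: }L\ge-\ell_v^2\text{ and the child is not close.}
\]
Descending by this rule gives a path $o=v_0,\dots,v_K=t$. We replace the subscript $v_k$ by
$k$, write $\delta_k=\qv{M^{v_{k+1}}-M^{v_k}}$, and let $I_1,I_2$ be the sets of steps of each
type. Put $H_i=\sum_{k\in I_i}a_k\ell_k$ and $H=H_1+H_2$, so that $H$ is at least the size of the
tree. By the definition of the exponents,
\begin{equation}\label{eq:telescope}
M^t_\infty-M^o_\infty\ge\sum_k\frac{\beta_k\delta_k^2}2
+\sum_{k\in I_1}\frac{\ell_k^2}{2\beta_k}-\sum_{k\in I_2}\frac{\ell_k^2}{\beta_k}.
\end{equation}
For $k\in I_2$ we have $\sum_{j\ge k}\delta_j\ge\qv{M^t-M^{v_k}}\ge a_k/2$. Exchanging the order
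of summation,
\[
\sum_k\lambda_k\delta_k=\sum_k\ell_k\sum_{j\ge k}\delta_j\ge\frac{H_2}2,\qquad
\sum_k\lambda_ka_k=\sum_k\ell_k\sum_{j\ge k}a_j\le\frac{4H}3.
\]
The Cauchy--Schwarz inequality now bounds the first two sums in \eqref{eq:telescope}:
\[
4\sum_k\frac{\lambda_k\delta_k^2}{a_k}\ge\frac{4(\sum_k\lambda_k\delta_k)^2}{\sum_k\lambda_ka_k}
\ge\frac{3H_2^2}{4H},\qquad
\frac1{16}\sum_{k\in I_1}\frac{a_k\ell_k^2}{\lambda_k}\ge\frac{H_1^2}{16\sum_k\lambda_ka_k}
\ge\frac{3H_1^2}{64H}.
\]
The third sum is at most $H_2/8$, because $\lambda_k\ge\ell_k$. With $x=H_2/H$, we conclude that
\[
\frac{M^t_\infty-M^o_\infty}H\ge\frac34x^2+\frac3{64}(1-x)^2-\frac x8
\ge\frac34x^2-\frac7{32}x+\frac3{64}\ge\frac{95}{3072}>\frac1{33}.
\]
This completes the proof. \qed

\subsection{Proof of Proposition \ref{prop:tail}}

Let $\ell=\sqrt{\log m}$, and let $\bar M$ be given by Lemma \ref{lem:weights} with
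$\beta=8\ell/a$. Write $\delta_t=\qv{M^t-\bar M}$. On $\mathcal E$, at most one index has
$\delta_t<a/2$. Hence, as above, some $t$ satisfies either $L_t\ge\ell^2/2$, or both
$L_t\ge-\ell^2$ and $\delta_t\ge a/2$. In either case,
\[
M^t_\infty-\bar M_\infty\ge\frac\beta4\delta_t^2+\frac{a\ell}{16}.
\]
Let $\theta=a\ell/(32\sigma^2)$, which is at most $\beta/4$. Since
$\frac12\qv{\bar M}^2\le\sigma^2+\delta_t^2$ on $\mathcal E$, we get
\[
\max_{t\in T}M^t_\infty\ge\bar M_\infty+\frac\theta2\qv{\bar M}^2+\frac{a\ell}{32}
\qquad\text{on }\mathcal E.
\]
Finally, $\E\exp(-\theta\bar M_\infty-\theta^2\qv{\bar M}^2/2)\le1$. By Markov's inequality, the
event in the statement has probability at most $e^{-\theta a\ell/64}$, as claimed. \qed

\section{Quadratic variation of linear statistics}\label{sec:qv}

We use three facts from \cite{BBL09}. The strongly Rayleigh property is preserved by
conditioning on the value of a coordinate. Distinct coordinates of a strongly Rayleigh vector
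are nonpositively correlated. Every strongly Rayleigh measure is a marginal of a
\emph{homogeneous} one, meaning one under which $\sum_ix_i$ is constant.

Padding the vectors of $T$ with zeros, we may therefore assume that the law $\mu$ of $X$ is
homogeneous. The rows of its covariance matrix then sum to zero, so that
\begin{equation}\label{eq:dirichlet}
V(u):=\Var X_u=\sum_{i<j}c_{ij}(u_i-u_j)^2,\qquad c_{ij}=-\Cov_\mu(x_i,x_j)\ge0.
\end{equation}

\subsection{Revealing one coordinate}

Let $\nu$ be a homogeneous strongly Rayleigh measure under which $x_k$ is not constant. Let
$\nu^0,\nu^1$ be its conditional laws given $x_k=0$ and $x_k=1$, and let $V^0(u),V^1(u)$ be the
corresponding variances of $\langle u,x\rangle$. The numbers
\[
P_j=\E_{\nu^0}x_j-\E_{\nu^1}x_j,\qquad j\ne k,
\]
are nonnegative by negative correlation, and they sum to one by homogeneity. Define
\begin{equation}\label{eq:hGamma}
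h(u)=\E_{\nu^1}\langle u,x\rangle-\E_{\nu^0}\langle u,x\rangle=\sum_{j\ne k}P_j(u_k-u_j),\qquad
\Gamma(u)=\sum_{j\ne k}P_j(u_k-u_j)^2.
\end{equation}

\begin{lemma}\label{lem:onestep}
For every $u\in\R^n$, it holds that $|V^1(u)-V^0(u)|\le\Gamma(u)-h(u)^2$.
\end{lemma}

\begin{proof}
Let $g_0,g_1$ be the generating polynomials of $\nu^0,\nu^1$ in the variables $(z_j)_{j\ne k}$,
and let $f=g_0/g_1$. Then $f$ is homogeneous of degree one, $f(\1)=1$, and
$\partial_jf(\1)=P_j$.

We first check that $\nabla^2f(\1)\preceq0$, which is a case of the concavity in \cite{BGLS01}.
The generating polynomial of $\nu$ is $(1-q)g_0+qz_kg_1$ for some $q\in(0,1)$. Suppose all $z_j$
with $j\ne k$ lie in the upper half-plane. Then $g_1(z)\ne0$, and $\operatorname{Im}f(z)\ge0$,
since otherwise the choice $z_k=-(1-q)f(z)/q$ would contradict stability. Thus, for a real vector
$y$, the real rational function $\zeta\mapsto f(y+\zeta\1)$ has nonnegative imaginary part on the
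upper half-plane. Such a function has the form $\alpha\zeta+\alpha'-\sum_ir_i/(\zeta-\zeta_i)$,
with real parameters and $r_i\ge0$. By homogeneity, for small $\lambda$,
\[
f(\1+\lambda y)=\alpha+\alpha'\lambda-\lambda^2\sum_i\frac{r_i}{1-\lambda\zeta_i}.
\]
Hence $\langle y,\nabla^2f(\1)y\rangle=-2\sum_ir_i\le0$.

Now take $y_j=u_j-u_k$. On the support of $\nu$, the statistics $\langle u,x\rangle$ and
$\sum_{j\ne k}y_jx_j$ differ by a constant. Therefore,
\[
V^0(u)-V^1(u)=\frac{\ud^2}{\ud\lambda^2}\log f\big((e^{\lambda y_j})_j\big)\Big|_{\lambda=0}
=\langle y,\nabla^2f(\1)y\rangle+\Gamma(u)-h(u)^2\le\Gamma(u)-h(u)^2.
\]
For the opposite inequality, consider the image of $\nu$ under $x\mapsto\1-x$. It is homogeneous.
It is also strongly Rayleigh, because $z\mapsto1/z$ exchanges the two half-planes and a real
stable polynomial has no zeros with all variables in the lower one. This map leaves $(P_j)$
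unchanged and exchanges $V^0$ with $V^1$.
\end{proof}

The quantity $\Gamma(u)$ can be large while $h(u)=0$, so the variance of a statistic may
fluctuate while its mean does not move. We get around this by lifting the values of $u$ to a
circle. For $\|u\|_\infty\le1$, define $u^\circ_j=(4-u_j^2)^{1/2}$.

\begin{lemma}\label{lem:circle}
If $\|u\|_\infty\le1$, then $V(u^\circ)\le V(u)/3$ and
$\Gamma(u)+\Gamma(u^\circ)\le4\sqrt{h(u)^2+h(u^\circ)^2}$.
\end{lemma}

\begin{proof}
The map $r\mapsto\sqrt{4-r^2}$ is $3^{-1/2}$-Lipschitz on $[-1,1]$, so the first claim follows
from \eqref{eq:dirichlet}. The points $\omega_j=(u_j,u_j^\circ)\in\R^2$ all have norm $2$. Thus
$|\omega_k-\omega_j|^2=2\langle\omega_k,\omega_k-\omega_j\rangle$. Averaging with the weights $P_j$
gives $\Gamma(u)+\Gamma(u^\circ)=2\langle\omega_k,(h(u),h(u^\circ))\rangle$, and the second claim
follows.
\end{proof}

\subsection{A Brownian embedding and its quadratic variation}

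We reveal the coordinates in order, using a Brownian motion $B$. This is a continuous version of
coordinate-by-coordinate localization \cite{CE22}. Set $\tau_0=0$ and $\mu_0=\mu$. At time
$\tau_{k-1}$, the measure $\nu=\mu_{\tau_{k-1}}$ is $\mu$ conditioned on the values of the first
$k-1$ coordinates. If $x_k$ is constant under $\nu$, set $\tau_k=\tau_{k-1}$. Otherwise, define
\[
q_s=\E_\nu x_k+B_s-B_{\tau_{k-1}},\qquad\mu_s=q_s\nu^1+(1-q_s)\nu^0,
\]
until the time $\tau_k$ at which $q_s$ first hits $\{0,1\}$. After $\tau_n$ the process is
constant. Then $(\mu_s)$ is a bounded continuous martingale that ends at a point mass. The
location of this mass has law $\mu$, and we identify it with $X$.

On $(\tau_{k-1},\tau_k]$, let $h_s$ and $\Gamma_s$ be the quantities \eqref{eq:hGamma} for $\nu$.
Set them to zero after $\tau_n$. The martingale
\[
M_s^u=\E_{\mu_s}\langle u,x\rangle-\E_\mu\langle u,x\rangle=\int_0^sh_r(u)\,\ud B_r
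\]
is linear in $u$ and ends at $X_u$. We write
$Q(u)=\qv{M^u}^2=\int_0^\infty h_s(u)^2\,\ud s$.

Let $V_s(u)$ be the variance of $\langle u,x\rangle$ under $\mu_s$. During the $k$th stage,
$V_s=q_sV^1+(1-q_s)V^0+q_s(1-q_s)h^2$. By It\^o's formula,
\begin{equation}\label{eq:dV}
\ud V_s(u)=\kappa_s(u)\,\ud B_s-h_s(u)^2\,\ud s,\qquad|\kappa_s(u)|\le\Gamma_s(u).
\end{equation}
Here $\kappa_s=V^1-V^0+(1-2q_s)h^2$ is a quadratic form in $u$, set to zero after $\tau_n$, and
the bound on it follows from Lemma \ref{lem:onestep}. Finally, for $\|u\|_\infty\le1$, put
\[
\bar h_s(u)=\sqrt{h_s(u)^2+h_s(u^\circ)^2},\qquad\bar Q_s(u)=\int_0^s\bar h_r(u)^2\,\ud r.
\]

\begin{proposition}\label{prop:qv}
There is a universal $C_0$ such that, for all $u\in\R^n$ and $x>0$, each of the inequalities
\begin{align}
\big|\sqrt{Q(u)}-\sqrt{V(u)}\big|&\le C_0\|u\|_\infty\sqrt x,\label{eq:qvconc}\\
|X_u|&\le C_0\big(\sqrt{V(u)x}+\|u\|_\infty x\big)\label{eq:bernstein}
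\end{align}
holds with probability at least $1-2e^{-x}$. Moreover, if $\|u\|_\infty\le1$, then
\begin{equation}\label{eq:moments}
\E\exp\big(\bar Q_\infty(u)/32\big)\le\exp\big(V(u)/12\big)
\qquad\text{and}\qquad\E X_u^4\lesssim V(u)^2+V(u).
\end{equation}
\end{proposition}

\begin{proof}
By scaling, it suffices to consider $\|u\|_\infty\le1$ and to prove
\eqref{eq:qvconc}--\eqref{eq:bernstein} with $1$ in place of $\|u\|_\infty$. Abbreviate $V=V(u)$,
$Q=Q(u)$, $\bar Q=\bar Q_\infty(u)$, and $\bar V=V(u)+V(u^\circ)\le4V/3$. The variance vanishes at
time $\tau_n$, so \eqref{eq:dV} gives
\[
Q-V=\int_0^\infty\kappa_s(u)\,\ud B_s,\qquad
\bar Q-\bar V=\int_0^\infty\big(\kappa_s(u)+\kappa_s(u^\circ)\big)\,\ud B_s.
\]
By \eqref{eq:dV} and Lemma \ref{lem:circle}, both integrals have quadratic variation at most
$16\bar Q$. The exponential supermartingale of the second one, with parameter $1/16$, yields
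\[
\E\exp\Big(\frac{\bar Q-\bar V}{16}-\frac{\bar Q}{32}\Big)\le1.
\]
This proves the first bound in \eqref{eq:moments}.

Let $N$ be either $Q-V$ or $X_u$. In both cases $N$ is the terminal value of a continuous
martingale whose quadratic variation $\langle N\rangle$ is at most $16\bar Q$. Write
$e^{\theta N}=(e^{2\theta N-2\theta^2\langle N\rangle})^{1/2}e^{\theta^2\langle N\rangle}$. For
$|\theta|\le1/32$, the Cauchy--Schwarz and Jensen inequalities give
\[
\E e^{\theta N}\le\big(\E e^{32\theta^2\bar Q}\big)^{1/2}
\le\big(\E e^{\bar Q/32}\big)^{512\theta^2}\le e^{43\theta^2V}.
\]
By Chernoff's bound, $|N|\lesssim\sqrt{Vx}+x$ with probability at least $1-2e^{-x}$. For $N=X_u$
this is \eqref{eq:bernstein}. For $N=Q-V$ it gives \eqref{eq:qvconc}: use
$|\sqrt Q-\sqrt V|\le|Q-V|/\sqrt V$ if $V\ge x$, and $|\sqrt Q-\sqrt V|\le|Q-V|^{1/2}$ otherwise.

Lastly, $\E\bar Q=\bar V$, so the Burkholder--Davis--Gundy inequality gives
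$\E X_u^4\lesssim\E Q^2\le V^2+16\bar V$.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:sudakov}}

Let $c_0=1/(64C_0^2)$, and suppose first that $\log m\le c_0a^2/b^2$. Apply \eqref{eq:qvconc} with
$x=4\log m$ to all $t\in T$ and to all differences $t-t'$. With probability at least
$1-m^{-2}-2m^{-3}\ge1-1/m$, we obtain
\[
\qv{M^t-M^{t'}}\ge a/2\quad\text{and}\quad\qv{M^t}\le\sigma+a/4\le2\sigma
\qquad\text{for all distinct }t,t'\in T.
\]
Here we used $a\le2\sigma$. Proposition \ref{prop:tail} now gives \eqref{eq:sudakovtail}. The
metric in which all distances equal $a/2$ has $\gamma_2\gtrsim a\sqrt{\log m}$, so
Theorem \ref{thm:mart} gives $S(T)\gtrsim a\sqrt{\log m}$.

If $2\le\exp(c_0a^2/b^2)<m$, we apply this conclusion to a subset of $T$ with
$\lfloor\exp(c_0a^2/b^2)\rfloor$ elements and obtain $S(T)\gtrsim a^2/b$.

In the remaining case, $a\lesssim b$. Let $u=t-t'$ for two distinct points of $T$. H\"older's
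inequality and \eqref{eq:moments}, applied to $u/(2b)$, give
\[
2S(T)\ge\E|X_u|\ge\frac{V(u)^{3/2}}{(\E X_u^4)^{1/2}}
\gtrsim\frac{V(u)}{\sqrt{V(u)}+b}\ge\frac{a^2}{a+b}\gtrsim\frac{a^2}b.
\]
This completes the proof. \qed

\subsection{Proof of Theorem \ref{thm:mmt}}

Write $\gamma_2=\gamma_2(T,d)$ and $\gamma_1=\gamma_1(T,\ell_\infty)$. A process whose increments
satisfy \eqref{eq:bernstein} obeys $S(T)\lesssim\gamma_2+\gamma_1$, by generic chaining with two
distances \cite[Theorem 3.5]{Dir15}. It remains to prove that $\gamma_2\lesssim S(T)+\gamma_1$. We
compare the random pseudometric $D(t,t')=\qv{M^t-M^{t'}}$ with $d$, and make up the deficit with
a small independent Gaussian process.

\paragraph{Comparison of the two distances.}
Intersect near-optimal admissible sequences for $d$ and $\ell_\infty$, and shift the index by
one. This gives an admissible sequence $(\mathcal A_k)$ such that, for all $t$,
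\[
\sum_k2^{k/2}\Delta_k(t)\lesssim\gamma_2,\qquad\sum_k2^k\Delta^\infty_k(t)\lesssim\gamma_1,
\]
where $\Delta_k(t)$ and $\Delta_k^\infty(t)$ are the diameters of $A_k(t)$ for $d$ and
$\ell_\infty$. Since $T$ is finite, we may assume that the cells are singletons for large $k$.
Choose a point in each cell, and let $\pi_k(t)$ be the point chosen in $A_k(t)$. By
\eqref{eq:qvconc} and a union bound, there are a universal $C$ and an event $\mathcal E$ of
probability at least $1/2$ on which
\[
|D(s,s')-d(s,s')|\le C2^{k/2}\|s-s'\|_\infty
\qquad\text{for all }k\ge0\text{ and }s,s'\in\pi_k(T)\cup\pi_{k+1}(T).
\]
Fix an integer $r\ge1$, to be chosen below, and define the deterministic numbers
\[
e_k(t)=C2^{(k+r)/2}\Delta_k^\infty(t)
+\sum_{l\ge k+r}\big(2\Delta_l(t)+C2^{l/2}\Delta_l^\infty(t)\big).
\]
Exchanging the order of summation shows that
\begin{equation}\label{eq:esum}
\max_{t\in T}\sum_k2^{k/2}e_k(t)\lesssim2^{-r/2}\gamma_2+2^{r/2}\gamma_1.
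\end{equation}

For $t\ne t'$, let $k$ be the last index with $A_k(t)=A_k(t')$, and let $j=k+r$. We have
$d(t,\pi_j(t))\le\Delta_j(t)$. On $\mathcal E$, summing along the chain
$\pi_j(t),\pi_{j+1}(t),\dots$ gives
\[
D(t,\pi_j(t))\le\sum_{l\ge j}\big(\Delta_l(t)+C2^{l/2}\Delta_l^\infty(t)\big).
\]
The same bounds hold for $t'$. Both $\pi_j(t)$ and $\pi_j(t')$ lie in $A_k(t)$, so on this pair
$d$ and $D$ differ by at most $C2^{j/2}\Delta_k^\infty(t)$. By the triangle inequality,
\begin{equation}\label{eq:deficit}
d(t,t')\le D(t,t')+e_k(t)+e_k(t')\qquad\text{on }\mathcal E.
\end{equation}

\paragraph{Adding a Gaussian process.}
Let $W^{k,A}$, for $k\ge0$ and $A\in\mathcal A_{k+1}$, be Brownian motions independent of each
other and of $B$. Define the finite sums
\[
R^t_s=\sum_ke_k(t)\,W^{k,A_{k+1}(t)}_{s\wedge1}.
\]
A union bound gives $\E\sup_{k,A}2^{-k/2}|W_1^{k,A}|\lesssim1$. Hence \eqref{eq:esum} also bounds
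$\E\max_tR^t_\infty$. For $t,t',k$ as above, the cells $A_{k+1}(t)$ and $A_{k+1}(t')$ are distinct.
By independence and \eqref{eq:deficit}, on $\mathcal E$,
\[
\qv{(M^t+R^t)-(M^{t'}+R^{t'})}^2\ge D(t,t')^2+e_k(t)^2+e_k(t')^2\ge\tfrac13d(t,t')^2.
\]
Applying Theorem \ref{thm:mart} to $(M^t+R^t)_{t\in T}$, we find
\[
\gamma_2\lesssim S(T)+2^{-r/2}\gamma_2+2^{r/2}\gamma_1,
\]
with a constant that does not depend on $r$. A large universal $r$ absorbs the middle term. \qed

\subsection{Proof of Theorem \ref{thm:clt}}

We use a smooth maximum, as in \cite{Cha05,CCK17}, and replace the unrevealed part of the process
by a Gaussian vector with the same conditional covariance, as in martingale versions of
Lindeberg's method \cite{Bol82}. The error terms are then absorbed by a small drift.

By scaling, assume that $b=1$. Enumerate $T=\{t_1,\dots,t_m\}$ and write $y_i=y_{t_i}$. For
$\beta\in(0,1]$, $z\in\R$ and $x\in\R^m$, set
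\[
F(x)=\frac1\beta\log\sum_{i=1}^me^{\beta(x_i+y_i)},\qquad
p_0=\frac1{1+e^{\beta(F(x)-z)}},\qquad p_i=p_0\,e^{\beta(x_i+y_i-z)},
\]
and $\Phi=1-p_0$. If $\Lambda$ is a standard logistic variable, then
$\Phi(x)=\P\{F(x)+\Lambda/\beta>z\}$.

\paragraph{Derivative bounds.}
Subscripts on $\Phi$ denote partial derivatives. We have $\Phi_i=\beta p_0p_i$. For a monomial
$\Pi=p_{i_1}\cdots p_{i_r}$ and $1\le j\le m$,
\[
\partial_j\Pi=\beta\,\Pi\sum_{l=1}^r(\1_{i_l=j}-p_j).
\]
This is a combination of monomials of degree at most $r+1$. The absolute values of its terms,
summed also over $j$, total at most $2r\beta\Pi$. Iterating,
\begin{equation}\label{eq:derivs}
\sum_{j,k}|\Phi_{ijk}|\le24\beta^2\Phi_i,\qquad\sum_{j,k,l}|\Phi_{ijkl}|\le192\beta^3\Phi_i.
\end{equation}
Fix $\eta>0$. For a positive semidefinite matrix $\Sigma$, let $U(x,\Sigma)=\E\Phi(x+Z)$ with
$Z\sim\mathsf N(0,\Sigma+\eta I)$. The function $U$ is smooth and bounded, and its derivatives in
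$x$ satisfy \eqref{eq:derivs}. Its derivative in $\Sigma$ in a symmetric direction $A$ is
$\frac12\sum_{i,j}A_{ij}U_{ij}$.

\paragraph{A supermartingale and a submartingale.}
Let $M_s=(M_s^{t_i})_i$ and $\bar Q_s=(\bar Q_s(t_i))_i$, and let $\Sigma_s$ be the covariance
matrix of $(\langle t_i,x\rangle)_i$ under $\mu_s$. Abbreviate $h_i=h_s(t_i)$ and
$\bar h_i=\bar h_s(t_i)$. Polarizing \eqref{eq:dV} gives
$\ud\Sigma_{ij}=\kappa_{ij}\,\ud B-h_ih_j\,\ud s$. Since $-\Gamma_s\le\kappa_s\le\Gamma_s$ as
quadratic forms, Lemma \ref{lem:circle} shows that
\[
|\kappa_{ij}|\le\sqrt{\Gamma_s(t_i)\Gamma_s(t_j)}\le4\sqrt{\bar h_i\bar h_j}.
\]
Apply It\^o's formula to $U(M_s\pm\eps\bar Q_s,\Sigma_s)$. The terms containing $U_{ij}h_ih_j$
cancel, and the drift equals
\[
\pm\eps\sum_iU_i\bar h_i^2+\frac12\sum_{i,j,k}U_{ijk}h_i\kappa_{jk}
+\frac18\sum_{i,j,k,l}U_{ijkl}\kappa_{ij}\kappa_{kl}.
\]
We have $|h_i\kappa_{jk}|\le4(\bar h_i^2+\bar h_j^2+\bar h_k^2)$ and
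$|\kappa_{ij}\kappa_{kl}|\le16(\bar h_i^2+\bar h_j^2+\bar h_k^2+\bar h_l^2)$. By \eqref{eq:derivs}
and the symmetry of the derivatives, the last two terms of the drift are together at most
$1680\beta^2\sum_iU_i\bar h_i^2$ in absolute value. Take $\eps=1680\beta^2$. Then the sign $+$ gives
a bounded submartingale and the sign $-$ gives a bounded supermartingale. Since $\Sigma_\infty=0$,
letting $\eta\to0$ yields, with $G=(G_{t_i})_i$,
\begin{equation}\label{eq:sandwich}
\E\Phi(M_\infty-\eps\bar Q_\infty)\le\E\Phi(G)\le\E\Phi(M_\infty+\eps\bar Q_\infty).
\end{equation}

\paragraph{Conclusion.}
With $\Lambda$ independent of everything else, put
$Y_\pm=F(M_\infty\pm\eps\bar Q_\infty)+\Lambda/\beta$ and $Y=F(G)+\Lambda/\beta$. As $z$ was
arbitrary, \eqref{eq:sandwich} says that $Y$ lies between $Y_-$ and $Y_+$ in the stochastic order.
Hence
\[
W_1(Y,Y_-)=\E Y-\E Y_-\le\E(Y_+-Y_-)\le2\eps\,\E\max_i\bar Q_\infty(t_i).
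\]
By \eqref{eq:moments} and Jensen's inequality,
$\E\max_i\bar Q_\infty(t_i)\lesssim\sigma^2+\log m$. Also, $F(x)$ is within $(\log m)/\beta$ of
$\max_i(x_i+y_i)$, and $\E|\Lambda|\lesssim1$. By the triangle inequality, the distance in the
theorem is at most a universal multiple of
\[
\beta^2(\sigma^2+\log m)+\frac{\log m}\beta.
\]
The choice $\beta^3=\log m/(\sigma^2+\log m)$ completes the proof. \qed

\section{Example: cap discrepancy of the harmonic ensemble}\label{sec:example}

Fix $D\ge2$. In this section, constants may depend on $D$. Let $\vol$ be the uniform probability
measure on $\mathbb S^D$, and let $\Pi_L$ be the orthogonal projection of $L^2(\vol)$ onto the
spherical harmonics of degree at most $L$. The \emph{harmonic ensemble} $\mathcal X$ is the
determinantal point process with kernel $\Pi_L$. It has $N\asymp L^D$ points. Its discrepancy is
\[
\operatorname{disc}(\mathcal X)=\sup_C\big|\,|\mathcal X\cap C|-N\vol(C)\big|,
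\]
where $C$ ranges over spherical caps. Beltr\'an, Marzo and Ortega-Cerd\`a \cite{BMO16} proved that
$\operatorname{disc}(\mathcal X)\lesssim L^{(D-1)/2}\log L$ with probability tending to one; see
also \cite{BEGLM26}. Borda, Grabner and Matzke \cite{BGM24} computed the mean square discrepancy.
With $C(x,r)=\{y:\langle x,y\rangle\ge r\}$, and with $\pi$ the uniform probability measure on
$\mathbb S^D\times[-1,1]$, their result gives
\begin{equation}\label{eq:bgm}
\int\Var|\mathcal X\cap C(x,r)|\,\ud\pi(x,r)\asymp L^{D-1}\log L.
\end{equation}
A typical cap thus fluctuates by a factor $\sqrt{\log L}$ less than the upper bound. We show that
the upper bound gives the true order.

\begin{corollary}\label{cor:harmonic}
There is $c_D>0$ such that, for all large $L$, with probability at least $1-2L^{-c_D}$,
\[
\operatorname{disc}(\mathcal X)\ge c_D\,L^{(D-1)/2}\log L.
\]
Consequently, $\operatorname{disc}(\mathcal X)\asymp N^{\frac12-\frac1{2D}}\log N$ with probability
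tending to one.
\end{corollary}

\begin{proof}
We first check that Theorem \ref{thm:sudakov} applies, with $b=1$, to the counts in finitely many
caps. Let $E_i$ be the atoms of the partition generated by the caps, and let $J_i$ be the Gram
matrix on $E_i$ of a real orthonormal basis of the range of $\Pi_L$. The counts in the atoms have
generating function $\det(\sum_iz_iJ_i)$. Write $J_i=\sum_j\xi_{ij}\xi_{ij}^\top$. By the
Cauchy--Binet formula, $\det(\sum_{i,j}z_{ij}\xi_{ij}\xi_{ij}^\top)$ is the generating polynomial
of a $\{0,1\}$-valued vector whose block sums have the law of these counts. It is stable, because
the imaginary part of the matrix is positive definite when all $z_{ij}$ lie in the upper
half-plane.

It remains to find many well-separated caps. Write $X_f$ for the centered linear statistic of
$f\in L^2(\vol)$, so that $\Var X_f=\|(I-\Pi_L)f\,\Pi_L\|_{\rm HS}^2$. Let $(Y_{li})_{i\le d_l}$ be a
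real orthonormal basis of the harmonics of degree $l$; here $d_l\asymp l^{D-1}$ for $l\ge1$. By
rotation invariance, the variables $X_{Y_{li}}$ are uncorrelated, with a variance $s_l$ that depends
only on $l$. Multiplication by $Y_{li}$ raises degrees by at most $l$, so in the formula for $s_l$
the right factor $\Pi_L$ may be replaced by $\Pi_L-\Pi_{L-l}$, with $\Pi_j=0$ for $j<0$. The kernel
of this projection is constant on the diagonal, whence
\[
s_l\le\operatorname{rank}(\Pi_L-\Pi_{L-l})\lesssim\min\{l,L\}\,L^{D-1}.
\]
By the Funk--Hecke formula, the centered count in $C(x,r)$ is
\[
X_{x,r}=\sum_{l\ge1}a_l(r)\sum_iY_{li}(x)X_{Y_{li}}.
\]
With $\alpha=D/2$, Rodrigues' formula expresses $a_l(r)$ as a constant multiple of
\[
\frac{(1-r^2)^\alpha P_{l-1}^{(\alpha,\alpha)}(r)}{l\,P_l^{(\alpha-1,\alpha-1)}(1)}.
\]
The numerator is $O(l^{-1/2})$ uniformly in $r$ \cite[Theorem 7.32.2]{Sze75}, and the denominator is
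of order $l^\alpha$. Thus $a_l(r)^2\lesssim l^{-D-1}$. In particular, uniformly over caps,
\begin{equation}\label{eq:capvar}
\Var X_{x,r}=\sum_{l\ge1}d_ls_la_l(r)^2\lesssim L^{D-1}\log L.
\end{equation}

The covariance operator of $(X_{x,r})$ on $L^2(\pi)$ has eigenvalues
$s_l\int a_l^2\,\ud\pi\lesssim L^{D-1}l^{-D}$, with multiplicities $d_l$. Its $k$th largest
eigenvalue is therefore $O(L^{D-1}/k)$, and the $m$ largest sum to $O(L^{D-1}\log(em))$. Its trace is
given by \eqref{eq:bgm}. Take $m=\lceil L^\eta\rceil$ with $\eta=\eta(D)>0$ small. For large $L$, the
remaining eigenvalues sum to more than $a^2$, where $a^2\asymp L^{D-1}\log L$.

By Ky Fan's principle, the $\pi$-average of the squared distance in $L^2(\P)$ from $X_{x,r}$ to any
subspace of dimension at most $m$ exceeds $a^2$. We can therefore select, one at a time, $m$ caps whose
centered counts are pairwise at distance at least $a$. For large $L$ we have $\log m\le ca^2$, and by
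\eqref{eq:capvar} we may take $\sigma\asymp a$. The claim now follows from \eqref{eq:sudakovtail}.
\end{proof}

\end{document}
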